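\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\xR{\mathbf{R}}
\def\xT{\mathbf{T}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}
\def\cG{\mathcal{G}}
\def\e{\eqref}
\def\dd{\,\mathrm{d}}

\title{A Brunn--Minkowski principle for the Hele-Shaw equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that the Hele-Shaw flow is concave with respect to Minkowski addition. If $K_t$ is what remains at time $t$ of a compact air region $K$, then
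$K_s+L_t\subset (K+L)_{(\sqrt s+\sqrt t)^2}$.
This holds in any dimension, for arbitrary compact sets and through all singularities. Firstly, we deduce that a convex bubble in a convex container remains convex and satisfies a Harnack inequality of Hamilton's type. Secondly, we obtain sharp Brunn--Minkowski and Pr\'ekopa--Leindler inequalities for the Coulomb energy, and more generally for the $H^{-1}$ norm of a domain, without any convexity assumption. They contain both Borell's inequality for the torsional rigidity and the recent inequality for the Coulomb energy of convex bodies. We also give a maximum principle for the curvature of periodic graphs in the plane.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Hele-Shaw equation}
Let $N\ge2$. By a \emph{container} we mean either a bounded open set $D\subset\xR^N$ which is regular for the Dirichlet problem (smooth or convex, for instance), or $D=\xR^N$ when $N\ge3$. In the latter case $\partial D$ stands for the point at infinity. Suppose that a compact set $K\subset D$ is filled with air, and that an incompressible liquid is pushed in from $\partial D$. If $K_t$ is the air region at time $t$, the velocity $v$ and the pressure $P$ satisfy
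\begin{equation}\label{Darcy}
\operatorname{div}v=0,\quad v=-\nabla P\quad\text{in }D\setminus K_t,\qquad
P=1\ \text{ on }\partial D,\qquad P=0\ \text{ on }K_t,
\end{equation}
and $K_t$ recedes with normal velocity $|\nabla P|$. More generally, if the dry region has porosity $\rho(x)$, the normal velocity is $|\nabla P|/\rho$. The previous case is $\rho=\one_K$.

Since bubbles may break up, one has to work with weak solutions. Following Baiocchi, Duvaut and Elliott--Janovsk\'y~\cite{EJ}, we take as unknown the time integral $u$ of the pressure.

\begin{definition}\label{D:weak}
A datum is a pair $(D,\rho)$, where $D$ is a container and $\rho\colon\xR^N\to[0,\infty)$ is upper semicontinuous with compact support in $D$. For $t\ge0$, we denote by $u(t)$ the unique continuous solution to
\begin{equation}\label{obstacle}
u(t)\ge0,\qquad \Delta u(t)=\rho\,\one_{\{u(t)>0\}}\quad\text{in }D,\qquad u(t)\to t\quad\text{at }\partial D.
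\end{equation}
The pressure $P$ is the left derivative of $u$ in time. The zero set and the arrival time are
$$
Z(t)=\{x\in D\,;\,u(t,x)=0\},\qquad T(x)=\sup\{t\ge0\,;\,x\in Z(t)\}.
$$
When $\rho=\one_K$, we set $K_t=K\cap Z(t)$.
\end{definition}

We refer to \cite{DF,EE,GV} for the classical theory of bubbles, to \cite{CR,Kim} for viscosity solutions and to \cite{CKM,FRS} for the singularities.

Our starting point is the paper \cite{A} by Alazard. There the liquid lies below a periodic graph $y=h(t,x)$ and is driven by gravity, so that $\partial_th+G(h)h=0$, where $G(h)$ is the Dirichlet-to-Neumann operator. He found a family of Lyapunov functionals which are convex in time, and he used a convexity inequality to control the pressure gradient at the free surface (see also \cite{AB,AK,AMS}). This raises the question of whether the flow itself has a convex structure, jointly in space and time, as the mean curvature flow does \cite{Ha,Hu}. A periodic graph cannot be convex unless it is flat, so the natural setting for this question is~\e{Darcy}.

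\subsection{Main results}
We show that such a structure exists and that it governs all solutions, convex or not.

\textbf{A Brunn--Minkowski principle.}
Our main result compares three solutions. We write $K+L=\{x+y\,;\,x\in K,\ y\in L\}$ and we agree that $0^{-1/2}=+\infty$.

\begin{theorem}\label{T1}
Consider three containers such that $D_1+D_2\subset D$.

$i)$ Let $K\subset D_1$ and $L\subset D_2$ be compact, and let $K$, $L$, $K+L$ evolve in $D_1$, $D_2$, $D$ respectively. Then, for all $s,t\ge0$,
\begin{equation}\label{BM}
K_s+L_t\subset (K+L)_{(\sqrt s+\sqrt t)^2}.
\end{equation}

$ii)$ More generally, consider data $(D_1,\rho_1)$, $(D_2,\rho_2)$, $(D,\rho)$ such that
\begin{equation}\label{H}
\rho(x_1+x_2)^{-1/2}\le\rho_1(x_1)^{-1/2}+\rho_2(x_2)^{-1/2}\qquad\text{for all }x_j\in D_j.
\end{equation}
Then, for all $t>0$ and $x_j\in D_j$,
\begin{equation}\label{BM2}
Z_1(t)+Z_2(t)\subset Z(t),\qquad P(t,x_1+x_2)\le\max\{P_1(t,x_1),P_2(t,x_2)\}.
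\end{equation}
\end{theorem}

\begin{remark}
\begin{enumerate}[i)]
\item The comparison principle gives \e{BM} with the time $s+t$, which is too weak for all the applications below. The time $(\sqrt s+\sqrt t)^2$ is optimal. Indeed, in $\xR^N$ there is equality when $K$ is convex, $L=\lambda K$ and $t=\lambda^2s$.
\item One ingredient of the proof is known. It is the behavior of the level sets of harmonic functions under Minkowski addition, which goes back to Gabriel~\cite{Ga} and Borell~\cite{Bo83} and has been applied to the stationary Bernoulli problem (see~\cite{BS}). We combine it with a first contact argument in the spirit of \cite{CR,Kim}. To our knowledge, Theorem~\ref{T1} is new even for smooth convex bodies.
\end{enumerate}
\end{remark}

\textbf{Convex bubbles and Lyapunov functionals.}
By comparing a solution with itself, we get the following result. A convex body is a compact convex set with non-empty interior.

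\begin{theorem}\label{T2}
Let $K$ be a convex body in a convex container $D$, and set $t_*=\max T$.

$i)$ The function $\sqrt T$ is concave on $K$, and the sublevel sets of the function $(\tau,x)\mapsto P(\tau^2,x)$ are convex subsets of $(0,\infty)\times D$.

$ii)$ For $0<t<t_*$, the bubble $K_t$ is a strictly convex body with analytic boundary. It is reduced to a point at time $t_*$.

$iii)$ Given a unit vector $\nu$, let $\mathcal V(t,\nu)=-\partial_t\max_{x\in K_t}x\cdot\nu$ be the speed of the front at the point with normal $\nu$. Then, in the sense of distributions on $(0,t_*)$,
\begin{equation}\label{Harnack}
\partial_t\mathcal V+\frac{\mathcal V}{2t}\ge0.
\end{equation}
\end{theorem}

\begin{remark}
\begin{enumerate}[i)]
\item We know of two cases in which the convexity of $K_t$ had been established. The first is the planar problem with a source at infinity, where conformal maps are available (see \cite{EE,GV}). The second is the limiting case where the air initially fills the container, which is the dead core problem (see \cite{FP,Ka}).
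\item The inequality \e{Harnack} has the same form, with the same constant, as Hamilton's Harnack inequality for the mean curvature flow \cite{Ha}, once the latter is written in the Gauss map parametrization \cite{An}.
\item The sets $Z(t)$ are also convex for a variable porosity, provided that $D$ and $\rho^{-1/2}$ are convex (see Corollary~\ref{C:means}).
\end{enumerate}
\end{remark}

For bubbles of any shape we obtain a Lyapunov functional which is constant for balls. Denote by $w(K)$ the average of $\max_{x\in K}x\cdot\nu$ over unit vectors $\nu$, that is, half the mean width of $K$.

\begin{corollary}\label{C:width}
Let $N\ge3$, $D=\xR^N$ and let $K$ be compact. Then $w(K_t)^2+2(N-2)t$ is non-increasing as long as $K_t\neq\emptyset$.
\end{corollary}

\textbf{Inequalities for the Coulomb energy.}
Theorem~\ref{T1} also has consequences in which the flow does not appear. Let $\cG_D=(-\Delta)^{-1}$ be the Dirichlet Green operator of an open set $D$, and set
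$$
E_D(\rho)=\int_D\rho\,\cG_D\rho\dd x=\|\rho\|_{\dot H^{-1}(D)}^2.
$$
For $N\ge3$, the Coulomb energy of a set $K$ is
$$
E(K)=E_{\xR^N}(\one_K)=c_N\iint_{K\times K}\frac{\dd x\dd y}{|x-y|^{N-2}}.
$$
Fix $\lambda_1,\lambda_2>0$ with $\lambda_1+\lambda_2=1$. We set $M_p(a_1,a_2)=(\lambda_1a_1^p+\lambda_2a_2^p)^{1/p}$ if $a_1a_2>0$, and $M_p(a_1,a_2)=0$ if $a_1a_2=0$. The cases $p=0,\pm\infty$ are understood as limits, here and in all formulas involving $p$.

\begin{theorem}\label{T3}
$i)$ Let $N\ge3$. For any compact sets $K,L\subset\xR^N$ of positive measure,
\begin{equation}\label{BME}
E(K+L)^{\frac1{N+2}}\ge E(K)^{\frac1{N+2}}+E(L)^{\frac1{N+2}},
\end{equation}
with equality if and only if $K$ and $L$ are homothetic convex bodies.

$ii)$ Let $N\ge2$ and $p\in[0,\infty]$. Let $\rho_1,\rho_2,\rho$ be non-negative measurable functions of finite energy on open sets $D_1,D_2,D$ (bounded if $N=2$). Assume that, for all $x_j\in D_j$,
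\begin{equation}\label{Hp}
\lambda_1x_1+\lambda_2x_2\in D,\qquad \rho(\lambda_1x_1+\lambda_2x_2)\ge M_p\big(\rho_1(x_1),\rho_2(x_2)\big).
\end{equation}
Then
\begin{equation}\label{BBL}
E_D(\rho)\ge M_q\big(E_{D_1}(\rho_1),E_{D_2}(\rho_2)\big)\quad\text{with}\quad q=\frac{p}{(N+2)p+2}.
\end{equation}
\end{theorem}

\begin{remark}
\begin{enumerate}[i)]
\item For \emph{convex} bodies, \e{BME} is a case of the inequalities for chord integrals proved very recently by Li, Wan and Zhang~\cite{LWZ} and by Liu, Lu and Sun~\cite{LLS}, who treat a whole range of Riesz kernels. For the Coulomb kernel, Theorem~\ref{T3} removes the convexity assumption and allows densities and boundaries.
\item When $p=\infty$ and the three densities are equal to $1$, \e{BBL} is Borell's inequality for the torsional rigidity~\cite{Bo85}. The classical approach \cite{Bo85,Ke} rests on the power concavity of the potential $\cG_D\rho$. This is not available here, since a Newtonian potential is not even log-concave. Our idea is to replace the potential by the arrival time, by means of the identity $E_D(\rho)=2\int\rho\,T\dd x$.
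\item For $p=0$, \e{BBL} says that the Pr\'ekopa--Leindler inequality remains true when the $L^1$ norm is replaced by the $\dot H^{-1}$ norm.
\item The exponent $q$ is optimal. For $p>0$, take $D$ convex, $\rho^p$ concave on a convex support, $D_j=a_jD$ and $\rho_j=a_j^{1/p}\rho(\cdot/a_j)$ with $\lambda_1a_1+\lambda_2a_2=1$. Then \e{BBL} is an equality. For $p=0$, take multiples of one log-concave function.
\end{enumerate}
\end{remark}

\textbf{Semiconvexity of graphs.}
We end with a complement about the equation studied in \cite{A}. For a periodic graph, the substitute for convexity is a lower bound on the curvature. Let $a=-\partial_yP|_{y=h}>0$ be the Rayleigh--Taylor coefficient. In the plane, the maximum principles of \cite{A,AMS} for first derivatives have the following second order counterpart. Its proof is independent of Theorem~\ref{T1} and is restricted to this dimension.

\begin{proposition}\label{P:graph}
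Let $h$ be a smooth solution to $\partial_th+G(h)h=0$ on $[0,t_0]\times\xT$, and set
$$
k_{\min}(t)=\min_{x\in\xT}\frac{\partial_x^2h}{a\,(1+(\partial_xh)^2)^2},\qquad a_0=\min_{x\in\xT}a(0,x).
$$
Then $k_{\min}$ is non-decreasing and $k_{\min}(t)\ge-1/(2a_0^2t)$.
\end{proposition}

\section{Preliminaries}

This section collects standard facts about \e{obstacle}. Limits at $\partial D$ are taken as $x$ leaves every compact subset of $D$. Differential inequalities hold in the sense of distributions, and $B(x,r)$ is an open ball.

\subsection{The obstacle problem}
Let $(D,\rho)$ be a datum. The potential $V=\cG_D\rho$ tends to $0$ at $\partial D$. To solve \e{obstacle}, set $\chi_\eta(s)=\min\{1,s_+/\eta\}$. Schauder's theorem gives a solution to $u=t-\cG_D(\rho\chi_\eta(u))$, and $u\ge0$ because $u$ is harmonic where it is negative. Let $\eta\to0$ along a subsequence. The limit belongs to $W^{2,r}_{\rm loc}$ for all finite $r$, so its Laplacian vanishes almost everywhere on its zero set. We thus obtain a $C^1$ solution, which satisfies
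\begin{equation}\label{rep}
u(t)=t-V+\cG_D\big(\rho\one_{Z(t)}\big),\qquad t-V\le u(t)\le t.
\end{equation}
Uniqueness follows from the next lemma.

\begin{lemma}\label{L:comp}
Let $D'\subset D$ be open. If $f\ge0$ is continuous on $D'$, $\Delta f\le\rho$ and $\liminf f\ge t$ at $\partial D'$, then $u(t)\le f$ in $D'$.
\end{lemma}
\begin{proof}
Where $u(t)>f$ we have $\Delta u(t)=\rho$. So $(u(t)-f)_+$ is subharmonic in $D'$, and it tends to $0$ at $\partial D'$.
\end{proof}

We have $u(0)=0$. The lemma shows that $t\mapsto u(t,x)$ is convex and that
\begin{equation}\label{Lip}
0\le u(t)-u(s)\le t-s\qquad\text{for }0\le s\le t.
\end{equation}
Hence, for $t>0$, the set $Z(t)$ is compact and
$$
Z(t)=\bigcap_{s<t}Z(s)=\{T\ge t\}.
$$
The lemma also shows that $Z(t)$ increases with $D$ and with $\rho$. Moreover, if $u'$ corresponds to $(D,\rho')$ with $\rho'\ge\rho$, then
\begin{equation}\label{stab}
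u(t)\le u'(t)+\cG_D(\rho'-\rho).
\end{equation}
Lastly, for $c,\lambda>0$, the solution with datum $(\lambda D,c\lambda^{-2}\rho(\cdot/\lambda))$ is $\tilde u(t,x)=cu(t/c,x/\lambda)$, so that
\begin{equation}\label{scaling}
\tilde Z(ct)=\lambda Z(t),\qquad \tilde P(ct,\lambda x)=P(t,x).
\end{equation}

\subsection{The pressure}\label{S:pressure}
Fix $t>0$. For $0<\delta<t$, set
$$
Q_\delta=\frac{u(t)-u(t-\delta)}{\delta}.
$$
This function is continuous, vanishes on $Z(t)$ and satisfies
\begin{equation}\label{Q}
\frac{u(t)}{t}\le Q_\delta\le1,\qquad \Delta Q_\delta=\frac{\rho}{\delta}\,\one_{Z(t-\delta)\setminus Z(t)}\ge0.
\end{equation}
By convexity in time, $Q_\delta$ increases to $P(t)$ as $\delta$ decreases to $0$. Therefore $P(t)$ is lower semicontinuous, takes values in $[0,1]$, tends to $1$ at $\partial D$, and vanishes exactly on $Z(t)$. Any compact subset of $D\setminus Z(t)$ is disjoint from $Z(t-\delta)$ for small $\delta$. So, by Harnack's theorem, $P(t)$ is harmonic in $D\setminus Z(t)$ and the convergence is locally uniform there.

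\subsection{Compactness and non-degeneracy}
We will use two classical facts (see \cite{Ca}). The first follows from Harnack's inequality and the second from comparison with a paraboloid.

\begin{lemma}\label{L:classical}
$i)$ Let $f_n\ge0$ be defined on balls $B(0,R_n)$ with $R_n\to\infty$. If $f_n(0)=0$ and $\Delta f_n$ is uniformly bounded, then a subsequence converges locally uniformly in $\xR^N$.

$ii)$ Let $f\ge0$ be continuous on $\overline B(z,r)$, with $\Delta f\ge m>0$ in $B(z,r)\cap\{f>0\}$. If $z$ is in the closure of $\{f>0\}$, then $\max f\ge mr^2/(2N)$.
\end{lemma}

\section{The Brunn--Minkowski principle}

This section contains the proof of Theorem~\ref{T1}. Let us first describe the mechanism. Suppose that $Z_1(t)+Z_2(t)$ touches $\partial Z(t)$ from inside at $x_1+x_2$, and let $\alpha_1,\alpha_2,\alpha$ be the slopes of the three pressures at $x_1$, $x_2$, $x_1+x_2$. The inequality of \S\ref{S:harm} gives $1/\alpha\ge1/\alpha_1+1/\alpha_2$. By the Cauchy--Schwarz inequality and \e{H}, this implies
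$$
\frac{\alpha}{\rho}\le\frac{\alpha_1}{\rho_1}+\frac{\alpha_2}{\rho_2},
$$
so the sum recedes at least as fast as $Z(t)$. The fronts need not be smooth, nor even move continuously. In \S\ref{S:speed} we therefore prove two one-sided forms of Darcy's law which hold at any contact point.

\subsection{Harmonic functions and Minkowski sums}\label{S:harm}
The next lemma is a version of the theorem of Gabriel and Borell \cite{Bo83,Ga}. We prove it because we need it for rough sets and for functions with critical points.

\begin{lemma}\label{L:Borell}
For $j=1,2$, let $P_j\colon D_j\to[0,1]$ be lower semicontinuous, harmonic in $\{P_j>0\}$, and tend to $1$ at $\partial D_j$. Let $Q\le1$ be continuous and subharmonic on $D_1+D_2$, with $Q\le0$ on $\{P_1=0\}+\{P_2=0\}$. Then
$$
Q(x_1+x_2)\le\max\{P_1(x_1),P_2(x_2)\}\qquad\text{for all }x_j\in D_j.
$$
\end{lemma}
\begin{proof}
Assume that the left-hand side exceeds the right-hand side by $4\eta>0$ at some point. This point lies in the compact set
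$$
\Sigma=\{P_1\le1-\eta\}\times\{P_2\le1-\eta\}.
$$
The compact sets $\{P_j\le\kappa\}$ decrease to $\{P_j=0\}$ as $\kappa\to0$. So we can fix $\kappa\in(0,\eta)$ such that
\begin{equation}\label{n1}
P_1(x_1)\le\kappa\ \text{ and }\ P_2(x_2)\le\kappa\quad\Longrightarrow\quad Q(x_1+x_2)\le\eta.
\end{equation}
Let $g$ be a smooth convex function with $g(s)=s_+$ for $|s|\ge\kappa$, and set $F(s_1,s_2)=s_2+g(s_1-s_2)$. Then $F$ is non-decreasing in each variable and $0\le F-\max\{s_1,s_2\}\le\kappa$. By mollifying $Q$ and adding a small multiple of $|x|^2$, we find a smooth function $\tilde Q$, defined near $\{x_1+x_2\,;\,(x_1,x_2)\in\Sigma\}$, with $\Delta\tilde Q>0$ and $|\tilde Q-Q|\le\eta/2$.

The function
$$
\Psi(x_1,x_2)=\tilde Q(x_1+x_2)-F\big(P_1(x_1),P_2(x_2)\big)
$$
is upper semicontinuous on $\Sigma$. Let $(x_1,x_2)$ be a maximum point. There $\Psi>5\eta/2$, hence $Q(x_1+x_2)>2\eta+\max_jP_j(x_j)$. In view of \e{n1} and $Q\le1$, we get
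$$
\kappa<\max\{P_1(x_1),P_2(x_2)\}<1-2\eta.
$$

If $P_1(x_1)=0$, then for $y$ near $x_2$ we have $(x_1,y)\in\Sigma$ and $\Psi(x_1,y)=\tilde Q(x_1+y)-P_2(y)$. This function of $y$ has a positive Laplacian, which is impossible at a maximum. The case $P_2(x_2)=0$ is excluded in the same way.

So each $P_j$ is harmonic near $x_j$, and $(x_1,x_2)$ is interior to $\Sigma$. With $\theta=g'(P_1(x_1)-P_2(x_2))$, the first order condition reads
$$
\nabla\tilde Q(x_1+x_2)=\theta\nabla P_1(x_1)=(1-\theta)\nabla P_2(x_2).
$$
Consequently, the Laplacian at $\xi=0$ of $\xi\mapsto\Psi(x_1+\theta\xi,x_2+(1-\theta)\xi)$ equals
$$
\Delta\tilde Q-g''\,\big|\theta\nabla P_1-(1-\theta)\nabla P_2\big|^2=\Delta\tilde Q>0.
$$
This is again a contradiction.
\end{proof}

\subsection{The speed of the front}\label{S:speed}
We will blow up $Q_\delta$ at the scale $\delta$ and apply the following lemma to the limit.

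\begin{lemma}\label{L:1D}
Let $f\ge0$ be continuous on $\xR^N$, let $m,l>0$, let $\nu$ be a unit vector and set $\Pi=\{X\,;\,X\cdot\nu<l\}$.

$i)$ If $\Delta f\le m\one_\Pi$ and $f(X)\ge\alpha(X\cdot\nu-l)$ with $\alpha>ml$, then $f(0)>0$.

$ii)$ If $f$ is subharmonic, $\Delta f\ge m$ in $\Pi\cap\{f>0\}$ and $f(X)\le\gamma(X\cdot\nu)_+$ with $0\le\gamma<ml$, then $f$ vanishes near $0$.
\end{lemma}
\begin{proof}
For $\sigma>0$, let $\phi$ be the $C^1$ function of $s=X\cdot\nu$ which vanishes for $s\le l-\sigma/m$, satisfies $\phi''=m$ on $(l-\sigma/m,l)$, and is affine with slope $\sigma$ for $s\ge l$. Thus $\Delta\phi=m\one_{\Pi\cap\{\phi>0\}}$.

In case $i)$, take $ml<\sigma<\alpha$ and consider $(\phi-f)_+$. In case $ii)$, take $\gamma<\sigma<ml$ and consider $(f-\phi)_+$. In both cases the function is subharmonic, bounded, and zero outside a slab. The mean value inequality on large balls shows that it vanishes identically. To conclude, observe that $\phi(0)>0$ in the first case and that $\phi=0$ near $0$ in the second.
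\end{proof}

In the next two lemmas, a datum $(D,\rho)$, a time $t>0$ and a unit vector $\nu$ are fixed.

\begin{lemma}\label{L:lower}
Let $x\in Z(t)$ and assume that $B(x+r\nu,r)\subset D\setminus Z(t)$. Then
$$
\alpha=\lim_{s\to0^+}\frac{P(t,x+s\nu)}{s}
$$
exists in $(0,+\infty]$. If $l>0$ and $l\rho(x)<\alpha$, then $Z(t-\delta)$ meets $B(x+r\nu,r-l\delta)$ for all small $\delta>0$.
\end{lemma}
\begin{proof}
Set $c=x+r\nu$. By the Riesz--Herglotz theorem, there is a unique finite positive measure $\mu\neq0$ on the unit sphere such that
\begin{equation}\label{n2}
P(t,c+r\xi)=\int\frac{1-|\xi|^2}{|\xi-\omega|^N}\dd\mu(\omega)\qquad\text{for }|\xi|<1.
\end{equation}
For $\xi=-(1-s/r)\nu$ we have $|\xi-\omega|^2=(s/r)^2+(1-s/r)|\nu+\omega|^2$. After factoring out $1-s/r$, monotone convergence shows that $\alpha$ exists and that
$$
\alpha=\frac2r\int\frac{\dd\mu(\omega)}{|\nu+\omega|^N}.
$$

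Set $r_\delta=r-l\delta$ and assume that $Z(t-\delta)\cap B(c,r_\delta)=\emptyset$ along a sequence $\delta\to0$. By \e{Q}, the function $\xi\mapsto Q_\delta(c+r_\delta\xi)$ is harmonic in the unit ball. It is thus represented as in \e{n2} by a measure $\mu_\delta$ of mass at most $1$. These functions converge locally uniformly to \e{n2}, so $\mu_\delta$ converges weakly to $\mu$.

Now introduce $f_\delta(X)=\delta^{-1}Q_\delta(x+\delta X)$. Then $f_\delta\ge0$, $f_\delta(0)=0$ and
$$
\Delta f_\delta(X)=\big(\rho\one_{Z(t-\delta)\setminus Z(t)}\big)(x+\delta X).
$$
By Lemma~\ref{L:classical}, we may assume that $f_\delta\to f$ locally uniformly. The rescaled balls $\delta^{-1}(B(c,r_\delta)-x)$ exhaust $\{X\cdot\nu>l\}$ and $\rho$ is upper semicontinuous. Hence $\Delta f\le\rho(x)\one_\Pi$.

Let $X\cdot\nu>l$ and write $x+\delta X=c+r_\delta\xi_\delta$. Then
$$
\xi_\delta\to-\nu,\qquad 1-|\xi_\delta|^2=\frac{2\delta}{r}(X\cdot\nu-l)+O(\delta^2).
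$$
For any $R>0$, the function $\min\{R,|\xi_\delta-\omega|^{-N}\}$ converges uniformly in $\omega$. It follows that
$$
f(X)\ge\frac2r(X\cdot\nu-l)\int\min\{R,|\nu+\omega|^{-N}\}\dd\mu(\omega).
$$
Choose $m>\rho(x)$ with $ml<\alpha$. Taking $R$ large, we get $f(X)\ge\alpha'(X\cdot\nu-l)$ for some $\alpha'>ml$. Then Lemma~\ref{L:1D} gives $f(0)>0$, whereas $f(0)=0$.
\end{proof}

\begin{lemma}\label{L:upper}
Let $z\in\partial Z(t)$. Assume that $\rho\ge m>0$ near $z$ and that
\begin{equation}\label{slope}
P(t,z+X)\le\gamma(X\cdot\nu)_++o(|X|)\qquad\text{as }X\to0.
\end{equation}
If $r>0$ and $ml>\gamma$, then $B(z-r\nu,r+l\delta)\not\subset Z(t-\delta)$ for all small $\delta>0$.
\end{lemma}
\begin{proof}
Assume that the inclusion holds along a sequence $\delta\to0$. As above, we may assume that $f_\delta(X)=\delta^{-1}Q_\delta(z+\delta X)$ converges locally uniformly to a subharmonic function $f\ge0$. Since $Q_\delta\le P(t)$, we have $f\le\gamma(X\cdot\nu)_+$.

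For $X$ in a compact subset of $\Pi$ and $\delta$ small, the point $z+\delta X$ belongs to $Z(t-\delta)$. Hence $f_\delta(X)=\delta^{-2}u(t,z+\delta X)$ on this subset, and $\Delta f_\delta\ge m$ at those of its points where $f_\delta>0$. Therefore $\Delta f\ge m$ in $\Pi\cap\{f>0\}$, and Lemma~\ref{L:1D} shows that $f$ vanishes near $0$. On the other hand, since $z\in\partial Z(t)$, Lemma~\ref{L:classical} gives $\max_{|X|\le R}f_\delta\ge mR^2/(2N)$ for each $R<l$ and small $\delta$. Letting $\delta\to0$, we reach a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}}
The main point is the inclusion in \e{BM2}, which we prove in the first four steps.

\smallskip
\emph{Step 1: reductions.} Let $0<\eta<t$. Choose smooth open sets $D_j'\Subset D_j$ which contain the support of $\rho_j$ and the compact set $\{u_j(t)\le t-\eta\}$. By Lemma~\ref{L:comp}, the solution $u_j'$ with datum $(D_j',\rho_j)$ satisfies $u_j'(t-\eta)\le u_j(t)$, so that $Z_j(t)\subset Z_j'(t-\eta)$. If the result is known for $D_1'$ and $D_2'$, we get $Z_1(t)+Z_2(t)\subset Z(t-\eta)$ and we let $\eta\to0$. We may thus assume that $\overline{D_1}+\overline{D_2}$ is a compact subset of $D$.

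For small $\eps>0$, set
$$
S^\eps=\overline{D_1}+\overline{D_2}+\overline B(0,2\eps)\subset D,\qquad
\rho^\eps(z)=\max_{\overline B(z,2\eps)}\rho+\eps\one_{S^\eps}(z).
$$
Then $(D,\rho^\eps)$ is a datum, and $\rho^\eps$ decreases to $\rho$ as $\eps\to0$. We mark the corresponding objects with a superscript $\eps$ and define
$$
d(t)=\operatorname{dist}\big(Z_1(t)+Z_2(t),\,\xR^N\setminus Z^\eps(t)\big)\in[0,+\infty].
$$
We claim that $d(t)>\eps$ for all $t\ge0$. Granting this, $u^\eps(t)$ vanishes on $Z_1(t)+Z_2(t)$. By \e{stab} and dominated convergence, so does $u(t)$, which is the desired inclusion.

\smallskip
\emph{Step 2: the first contact.} We have $d(0)\ge2\eps$. Suppose that $d(s)>\eps$ and pick $\eta\in(0,\eps/2)$ with $d(s)>\eps+2\eta$. If $z$ is within distance $\eps+\eta$ of $Z_1(s)+Z_2(s)$, then $\overline B(z,\eta)\subset Z^\eps(s)\cap S^\eps$. On this ball, $\rho^\eps\ge\eps$ and $u^\eps(s+\delta)\le\delta$ by \e{Lip}. Lemma~\ref{L:classical} then shows that $z\in Z^\eps(s+\delta)$ for $\delta<\eps\eta^2/(2N)$. So $d>\eps$ on an interval to the right of $s$.

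If the claim is false, there is therefore a first time $t>0$ at which $d(t)\le\eps$. Since $d(s)>\eps$ for $s<t$, and since $Z^\eps(t)=\bigcap_{s<t}Z^\eps(s)$, we have
\begin{equation}\label{n3}
Z_1(t)+Z_2(t)+\overline B(0,\eps)\subset Z^\eps(t).
\end{equation}
Hence $d(t)=\eps$. By compactness, there are $x_j\in Z_j(t)$ and a unit vector $\nu$ such that
$$
z=x_1+x_2+\eps\nu\in\partial Z^\eps(t).
$$
The ball $B(x_j+\eps\nu,\eps)$ does not meet $Z_j(t)$, for otherwise \e{n3} would make $z$ an interior point of $Z^\eps(t)$. Fix $r\in(0,\eps/3)$ so small that $B(x_j+r\nu,r)\subset D_j$ for $j=1,2$. Let $\alpha_j\in(0,+\infty]$ be the slope of $P_j(t)$ at $x_j$ given by Lemma~\ref{L:lower}. Notice also that
$$
\rho^\eps\ge m:=\rho(x_1+x_2)+\eps\qquad\text{on }B(z,\eps).
$$

\smallskip
\emph{Step 3: comparison of the speeds.} We now find positive numbers $\gamma,l_1,l_2$ such that $P^\eps$ satisfies \e{slope} at $z$ and
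\begin{equation}\label{n4}
l_1\rho_1(x_1)<\alpha_1,\qquad l_2\rho_2(x_2)<\alpha_2,\qquad m(l_1+l_2)>\gamma.
\end{equation}

Suppose first that $\alpha_j=\infty$ or $\rho_j(x_j)=0$ for some $j$. Then $l_j$ can be taken arbitrarily large, and any finite $\gamma$ will do. The subharmonic functions $Q^\eps_\delta\le1$ vanish on $\overline B(x_1+x_2,\eps)$. Compare them with the radial harmonic function in the concentric annulus which equals $0$ at radius $\eps$ and $1$ at radius $2\eps$. This gives \e{slope} with $\gamma=C_N/\eps$.

Suppose now that the $\alpha_j$ are finite and the $\rho_j(x_j)$ are positive. By \e{n3}, Lemma~\ref{L:Borell} applies to $Q_\delta^\eps(\cdot+\xi)$ for each $|\xi|\le\eps$. Letting $\delta\to0$, we obtain
\begin{equation}\label{n5}
P^\eps(t,y_1+y_2+\xi)\le\max\{P_1(t,y_1),P_2(t,y_2)\}\qquad(y_j\in D_j,\ |\xi|\le\eps).
\end{equation}
Let $\theta\in(0,1)$ and define $\gamma$ by $1/\gamma=\theta(1/\alpha_1+1/\alpha_2)$. For small $s\ge0$, the points $y_j=x_j+(\theta s/\alpha_j)\nu$ satisfy $P_j(t,y_j)\le s$. By \e{n5},
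$$
P^\eps(t)\le s\qquad\text{on }\overline B\big(x_1+x_2+(s/\gamma)\nu,\eps\big).
$$
For small $X$, this ball contains $z+X$ if we take $s=\gamma\big((X\cdot\nu)_++|X|^2/\eps\big)$. This proves \e{slope}. Moreover, the Cauchy--Schwarz inequality and \e{H} give
$$
\Big(\frac{\alpha_1}{\rho_1(x_1)}+\frac{\alpha_2}{\rho_2(x_2)}\Big)\Big(\frac1{\alpha_1}+\frac1{\alpha_2}\Big)
\ge\big(\rho_1(x_1)^{-1/2}+\rho_2(x_2)^{-1/2}\big)^2\ge\frac1{\rho(x_1+x_2)}>\frac1m.
$$
So \e{n4} holds with $l_j=\theta\alpha_j/\rho_j(x_j)$, provided that $\theta$ is close to $1$.

\smallskip
\emph{Step 4: the contradiction.} By Lemmas~\ref{L:lower} and~\ref{L:upper}, for small $\delta>0$ there are points $x_j'\in Z_j(t-\delta)$ and $z'\notin Z^\eps(t-\delta)$ such that
$$
|x_j'-x_j-r\nu|<r-l_j\delta,\qquad |z'-z+r\nu|<r+(l_1+l_2)\delta.
$$
Since $(z-r\nu)-(x_1+r\nu)-(x_2+r\nu)=(\eps-3r)\nu$, we infer that
$$
d(t-\delta)\le|z'-x_1'-x_2'|<(\eps-3r)+3r=\eps.
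$$
This contradicts the choice of $t$ and proves the claim.

\smallskip
\emph{Step 5: the remaining statements.} Return to the original containers. Now that the inclusion in \e{BM2} is known, Lemma~\ref{L:Borell} applies to $P_1(t)$, $P_2(t)$ and $Q_\delta$. Letting $\delta\to0$ gives the inequality for the pressures, and $ii)$ is proved.

To obtain $i)$ for $s,t>0$, apply $ii)$ at time $1$ with
$$
\rho_1=\frac{\one_K}{s},\qquad\rho_2=\frac{\one_L}{t},\qquad\rho=\frac{\one_{K+L}}{(\sqrt s+\sqrt t)^2},
$$
and use \e{scaling}. If $s=0$, observe that $x+L\subset K+L$ and $x+D_2\subset D$ for each $x\in K$, so that $x+L_t\subset(K+L)_t$ by monotonicity. The case $t=0$ is symmetric. \qed

\subsection{Other means}
By scaling, Theorem~\ref{T1} contains a one-parameter family of inequalities. We use the following form of H\"older's inequality (see \cite[\S10]{Gar}): if $p+p'>0$, then
\begin{equation}\label{Holder}
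M_p(a_1,a_2)\,M_{p'}(b_1,b_2)\ge M_{\frac{pp'}{p+p'}}(a_1b_1,a_2b_2).
\end{equation}

\begin{corollary}\label{C:means}
Consider three data satisfying \e{Hp} with $p\in[-1/2,\infty]$, and set $\beta=p/(1+2p)\in[-\infty,1/2]$. Let $x_j\in D_j$, $t_j>0$ and $x=\lambda_1x_1+\lambda_2x_2$. Then
$$
P\big(M_\beta(t_1,t_2),x\big)\le\max_{j=1,2}P_j(t_j,x_j),\qquad
T(x)\ge M_\beta\big(T_1(x_1),T_2(x_2)\big).
$$
\end{corollary}
\begin{proof}
Set $t=M_\beta(t_1,t_2)$, so that $1/t=M_{-\beta}(1/t_1,1/t_2)$. We apply \e{Holder} with $p'=-\beta$. This is allowed since $p-\beta=2p^2/(1+2p)$, the cases $p=-1/2,0,\infty$ being obtained as limits. We get
$$
\frac{\rho(\lambda_1y_1+\lambda_2y_2)}{t}\ge M_{-1/2}\Big(\frac{\rho_1(y_1)}{t_1},\frac{\rho_2(y_2)}{t_2}\Big)\qquad\text{for all }y_j\in D_j.
$$
This is \e{H} for the data $\big(\lambda_jD_j,\,t_j^{-1}\lambda_j^{-2}\rho_j(\cdot/\lambda_j)\big)$ and $(D,\rho/t)$. The first inequality follows from \e{BM2} at time $1$ and from \e{scaling}. The second is trivial if $T_1(x_1)T_2(x_2)=0$, and otherwise follows from the first with $t_j=T_j(x_j)$.
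\end{proof}

\section{Convex bubbles and Lyapunov functionals}

We turn to the geometric consequences.

\begin{proof}[Proof of Theorem~\ref{T2}]
Apply \e{BM} to the sets $\lambda_jK$ in the containers $\lambda_jD$, at the times $\lambda_j^2\tau_j^2$. Since $K$ and $D$ are convex, \e{scaling} gives
\begin{equation}\label{n6}
\lambda_1K_{\tau_1^2}+\lambda_2K_{\tau_2^2}\subset K_{(\lambda_1\tau_1+\lambda_2\tau_2)^2}\qquad\text{for all }\tau_1,\tau_2\ge0.
\end{equation}
As the weights are arbitrary, this means that $\sqrt T$ is concave on $K$. In particular each $K_t$ is convex. The statement about $P$ is Corollary~\ref{C:means} with $p=\infty$. This proves $i)$.

By \e{n6}, the function $\tau\mapsto\max_{x\in K_{\tau^2}}x\cdot\nu$ is concave on $[0,\sqrt{t_*}]$. Its derivative is $-2\tau\mathcal V(\tau^2,\nu)$. So $\sqrt t\,\mathcal V(t,\nu)$ is non-decreasing, which is $iii)$.

It remains to prove $ii)$. Let $t>0$. The function $u(t)$ is harmonic in $D\setminus K$, and each point of this set is joined to $\partial D$ by a ray which avoids $K$. Hence $u(t)>0$ in $D\setminus K$. Since $\nabla u(t)=0$ on $Z(t)$, Hopf's lemma shows that $Z(t)=K_t$ lies in the interior of $K$.

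By \e{rep}, the set $Z(t)$ is empty for $t>\max V$. It has positive measure for $t<\max V$, because otherwise $u(t)=t-V$ would be negative somewhere. Thus $t_*=\max V$, and $K_t$ is a convex body for $0<t<t_*$. Near $\partial K_t$ we have $\Delta u(t)=\one_{\{u(t)>0\}}$. For this equation, the free boundary is analytic near any point where the zero set has positive density, by the theorems of Caffarelli~\cite{Ca} and Kinderlehrer--Nirenberg~\cite{KN}. So $\partial K_t$ is a compact analytic hypersurface, and therefore it contains no segment.

Finally, Lemma~\ref{L:comp} and \e{rep} give $u(t_*)=t_*-V$. This function is analytic in the interior of $K$. If it vanished on a segment, it would vanish on the whole chord of $K$ through this segment, which is impossible since $K_{t_*}\cap\partial K=\emptyset$. So the convex set $K_{t_*}$ is a point.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:width}]
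By \e{Q}, the function $u(s+t)-u(s)$ vanishes exactly on $Z(s+t)$ and solves \e{obstacle} with $\rho=\one_{K_s}$. Hence $K_{s+t}=(K_s)_t$, and it is enough to compare the times $0$ and $t$.

Let $R>w(K)$. By approximating the Haar measure, we find rotations $O_1,\dots,O_n$ such that the support function of $\frac1n\sum_jO_jK$ is at most $R$. This set is then contained in $\overline B(0,R)$. A direct computation shows that $\overline B(0,R)$ evolves into the ball of radius $\sqrt{R^2-2(N-2)t}$, until it disappears. Using \e{BM} repeatedly, together with \e{scaling}, we get
$$
\frac1n\sum_{j}O_jK_t\subset\Big(\frac1n\sum_jO_jK\Big)_t\subset\overline B\Big(0,\sqrt{R^2-2(N-2)t}\Big).
$$
Since $w$ is monotone, additive and invariant under rotations, we conclude that $w(K_t)^2\le R^2-2(N-2)t$. Now let $R\to w(K)$.
\end{proof}

\section{The Coulomb energy}

The proof of Theorem~\ref{T3} is based on an exact identity.

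\begin{lemma}\label{L:energy}
For any datum $(D,\rho)$, there holds
$\displaystyle E_D(\rho)=2\int_D\rho\,T\dd x$.
\end{lemma}
\begin{proof}
Set $\rho_t=\rho\one_{Z(t)}$, $V_t=\cG_D\rho_t$ and $e(t)=E_D(\rho_t)$. Then $e(0)=E_D(\rho)$ and $e(t)=0$ for $t>\max V$. For $0\le s<t$, the symmetry of $\cG_D$ gives
$$
e(s)-e(t)=\int_D(\rho_s+\rho_t)(V_s-V_t)\dd x.
$$
By \e{rep}, we have $V_s-V_t=(t-s)-(u(t)-u(s))$. This function takes values in $[0,t-s]$ and equals $t-s$ on $Z(t)$. Consequently,
$$
2(t-s)\int_D\rho_t\dd x\le e(s)-e(t)\le2(t-s)\int_D\rho_s\dd x.
$$
We sum over partitions whose mesh tends to zero. Since $t\mapsto\int\rho_t\dd x$ is monotone, we obtain
\[
E_D(\rho)=2\int_0^\infty\int_{\{T\ge t\}}\rho\dd x\dd t=2\int_D\rho\,T\dd x.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
$i)$ Let $T_K$ be the arrival time for $(\xR^N,\one_K)$. It is bounded and upper semicontinuous, so the set
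$$
\widehat K=\big\{(x,\zeta)\in K\times\xR^2\,;\,|\zeta|^2\le T_K(x)\big\}\subset\xR^{N+2}
$$
is compact. By Lemma~\ref{L:energy} and \e{BM},
$$
|\widehat K|=\pi\int_KT_K\dd x=\frac\pi2E(K),\qquad \widehat K+\widehat L\subset\widehat{K+L}.
$$
So \e{BME} follows from the Brunn--Minkowski inequality for the volume in $\xR^{N+2}$. For compact sets of positive measure, the latter is an equality only for homothetic convex bodies (see \cite{Gar}). Hence equality in \e{BME} forces $\widehat K$ and $\widehat L$ to be homothetic convex bodies, and the same is then true of their projections $K$ and $L$. The converse holds because $E$ is translation invariant and homogeneous of degree $N+2$.

$ii)$ Assume first that the three pairs are data in the sense of Definition~\ref{D:weak}. Set $f=\rho T$ and $f_j=\rho_jT_j$, extended by zero. By Corollary~\ref{C:means} and \e{Holder},
$$
f(\lambda_1x_1+\lambda_2x_2)\ge M_\sigma\big(f_1(x_1),f_2(x_2)\big)\quad\text{with}\quad\sigma=\frac{p}{2+2p}\ge0.
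$$
Under this condition, the Borell--Brascamp--Lieb inequality (see \cite[\S10]{Gar}) asserts that
$$
\int f\dd x\ge M_{\frac{\sigma}{1+N\sigma}}\Big(\int f_1\dd x,\int f_2\dd x\Big).
$$
Since $\sigma/(1+N\sigma)=q$, Lemma~\ref{L:energy} gives \e{BBL}.

In the general case, consider smooth open sets $D_j'\Subset D_j$ and functions $0\le\rho_j'\le\rho_j$ which take finitely many values and are such that $\{\rho_j'\ge c\}$ is a compact subset of $D_j'$ for all $c>0$. Choose a smooth open set $D'\Subset D$ containing $\lambda_1\overline{D_1'}+\lambda_2\overline{D_2'}$, and define
$$
\rho'(x)=\sup\big\{M_p(\rho_1'(x_1),\rho_2'(x_2))\,;\,x=\lambda_1x_1+\lambda_2x_2\big\}\le\rho(x).
$$
For $c>0$, the set $\{\rho'\ge c\}$ is a finite union of compact subsets of $D'$, and $\rho'$ takes finitely many values. So $(D',\rho')$ is a datum. As the energy increases with the domain and the density, the first case gives
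$$
E_D(\rho)\ge E_{D'}(\rho')\ge M_q\big(E_{D_1'}(\rho_1'),E_{D_2'}(\rho_2')\big).
$$
By inner regularity of the Lebesgue measure, we can let $D_j'$ increase to $D_j$ and $\rho_j'$ increase to $\rho_j$ almost everywhere. The Green function of $D_j'$ increases to that of $D_j$, and \e{BBL} follows by monotone convergence.
\end{proof}

\section{Semiconvexity of graphs}

This last section is devoted to Proposition~\ref{P:graph}. We need two results which are central in \cite{A}. The first is the bound $a\ge a_0$ (see also \cite{AMS}). The second is the C\'ordoba--C\'ordoba inequality $\Lambda\Phi(f)\le\Phi'(f)\Lambda f$, where $\Phi$ is convex and $\Lambda=(-\partial_\xi^2)^{1/2}$ (see \cite{AMS,CC}).

\begin{proof}[Proof of Proposition~\ref{P:graph}]
The equation reads $\partial_t(h+t)=a(1+(\partial_xh)^2)$. So the graph of $h+t$ moves with normal velocity $|\nabla P|=a\sqrt{1+(\partial_xh)^2}$. Let $F(t,\cdot)$ be a conformal map from the lower half-plane onto $\{y<h+t\}$, depending smoothly on $t$, such that $F(t,\zeta)-\zeta$ is periodic and bounded. In the variable $\zeta$ the pressure is $-\operatorname{Im}\zeta$. On the real axis $\zeta=\xi$ we write
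$$
\log\partial_\zeta F=\ell+i\theta,\qquad A=e^{-2\ell}=|\nabla P|^2\ge a_0^2,\qquad k=\partial_\xi\theta.
$$
Then $k$ is the curvature divided by $|\nabla P|$, so that $\min k=k_{\min}$. This number is non-positive since $k$ has mean zero.

The law of motion states that $\partial_tF/\partial_\zeta F=b+iA$ on the real axis, for some real function $b$. The functions $\partial_tF/\partial_\zeta F$ and $\log\partial_\zeta F$ are holomorphic, periodic and bounded. So the Cauchy--Riemann equations give
$$
\partial_\xi b=\Lambda A,\qquad\partial_\xi\ell=\Lambda\theta,\qquad k=-\Lambda\ell.
$$
Taking the imaginary part of
$\partial_t(\ell+i\theta)=\partial_\xi(b+iA)+(b+iA)\partial_\xi(\ell+i\theta)$,
we find $\partial_t\theta=bk-A\partial_\xi\ell$. We differentiate once more to get
\begin{equation}\label{n7}
\partial_tk-b\,\partial_\xi k+A\Lambda k=k\Lambda A+2A(\partial_\xi\ell)^2.
\end{equation}
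The C\'ordoba--C\'ordoba inequality with $\Phi(\ell)=e^{-2\ell}$ gives $\Lambda A\le2Ak$. At a minimum point of $k$ we have $k\le0$, $\partial_\xi k=0$ and $\Lambda k\le0$, so \e{n7} implies $\partial_tk\ge2Ak^2$. Hence the Lipschitz function $k_{\min}$ satisfies $k_{\min}'\ge2a_0^2k_{\min}^2$ almost everywhere. Both assertions follow by integration.
\end{proof}

\end{document}
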